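\documentclass{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P^1}

\title{Asymptotics of the optimal condition number of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the least Shub--Smale condition number of a complex polynomial of degree $N$ is asymptotic to $c\sqrt N$ for a constant $c$, and that $0.5140<c<0.5150$. The existence of the limit and the upper bound follow from a procedure that transfers a planar pattern of zeros to the sphere while controlling the derivative at every root. The lower bound follows from an inequality valid in every degree. We also show that the mass of asymptotically optimal polynomials is uniformly distributed.
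\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Well-conditioned polynomials and point configurations}

The condition number of a polynomial measures how strongly its roots respond to a perturbation of the coefficients. It governs the step size in homotopy methods for solving equations \cite{SS1}, so polynomials with a small condition number are natural starting points for these methods.

Let $f(x_0,x_1)=\sum_{k=0}^N c_kx_0^{N-k}x_1^k$ be a nonzero complex polynomial, written in homogeneous form. Its Bombieri--Weyl norm is given by $\|f\|^2=\sum_k\binom Nk^{-1}|c_k|^2$. For a root $\zeta$ in the complex projective line $\PP$, let $|Df(\zeta)|$ be the modulus of the derivative of $f$ at a unit representative of $\zeta$, in a unit direction orthogonal to it. Following Shub and Smale, put
\[
 \mu(f,\zeta)=\frac{\sqrt N\,\|f\|}{|Df(\zeta)|},\qquad
 \mu(f)=\max_{f(\zeta)=0}\mu(f,\zeta),\qquad
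 \mu_N=\min_{\deg f=N}\mu(f).
\]

Shub and Smale \cite{SS3} asked for explicit polynomials with $\mu(f)\le N$, and showed that points of small logarithmic energy on the sphere are the roots of well-conditioned polynomials. This is the origin of Smale's seventh problem \cite{Smale}. Beltr\'an, Etayo, Marzo, and Ortega-Cerd\`a \cite{BEMO} answered the question of Shub and Smale and proved that $\mu_N$ has order $\sqrt N$. The implied constants were then studied by Etayo \cite{Etayo} and by Beltr\'an and Lizarte \cite{BL}. The lower bounds in these works come from the minimal logarithmic energy and give constants below $0.48$, while the upper bounds are several times larger. To our knowledge, it has remained open whether $\mu_N/\sqrt N$ converges. We show that it does, and locate the limit to within $0.2\%$.

For functionals that are sums of local contributions, the existence of such limits is usually proved by tiling a large set with copies of a nearly optimal configuration. This scheme was applied to quantization by Gruber \cite{Gruber} and to hypersingular energies by Hardin and Saff \cite{HS}, and was formulated for general short-range interactions by Hardin, Saff, and Vlasiuk \cite{HSV}. For the logarithmic energy the tiles must first be screened, as in the work of Sandier and Serfaty \cite{SaSe}; see B\'etermin and Sandier \cite{BS} for the sphere.

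Our proof also uses tiling. The additional difficulty is that $\mu(f)$ is a maximum, so a single poorly placed root between two tiles spoils the construction. We therefore displace the roots slightly, in such a way that $|f|$ is multiplied by a large factor near the boundary of each tile. This factor absorbs all the errors made between the tiles, and is still too small to affect the leading term of $\|f\|$.

\subsection{Notation and basic definitions}

We write $Q(r)=[-r,r]^2\subset\C$, and $D(z,r)$ for the disc with center $z$ and radius $r$. For a set $Y$ we put $d(z,Y)=\min\{1,\dist(z,Y)\}$. The invariant probability measure on $\PP$ is denoted by $\sigma$. We regard $|f|$ as a function on $\PP$ by evaluating $f$ at unit vectors. Then
\[
 \|f\|^2=(N+1)\int|f|^2\,d\sigma .
\]

By $S_N$ we denote $\PP$ with the round metric of total area $\pi N$. A \emph{chart} is a map $z\mapsto \mathcal U[1:z/\sqrt N]$ with $\mathcal U$ unitary, and its \emph{center} is the image of $0$. In a chart the metric is $|dz|/(1+|z|^2/N)$. With $F(z)=(f\circ\mathcal U)(1,z/\sqrt N)$ we have
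\begin{equation}\label{eq:chart}
 \log|f|^2=\log|F|^2-|z|^2-q_N,\qquad q_N(z):=N\log\Big(1+\frac{|z|^2}N\Big)-|z|^2=O\Big(\frac{|z|^4}N\Big).
\end{equation}

Laplacians are understood as measures, and a function is identified with the measure having that density with respect to area. On $S_N$, the function $u=\log|f|^2$ satisfies
\begin{equation}\label{eq:poisson}
 \Delta u=4\pi\sum_{j=1}^N\delta_{\zeta_j}-4,
\end{equation}
where $\zeta_j$ are the roots. Conversely, since harmonic functions on the sphere are constant, every solution of \eqref{eq:poisson} equals $\log|f|^2$ for a polynomial $f$ of degree $N$.

For a function with a logarithmic singularity at $\zeta$, on the plane or on $S_N$, we write
\[
 u^\flat(\zeta)=\lim_{z\to\zeta}\big(u(z)-2\log\dist(z,\zeta)\big).
\]
The \emph{slope} of $f$ at a root is $a(\zeta)=|Df(\zeta)|/\sqrt N$. Thus $\mu(f,\zeta)=\|f\|/a(\zeta)$, and $a(\zeta)^2=\exp u^\flat(\zeta)$ for $u=\log|f|^2$. It follows that
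\begin{equation}\label{eq:EN}
 \mu_N^2=(N+1)E_N,\qquad E_N:=\min\Big\{\int|f|^2d\sigma:\ \deg f=N,\ \text{all slopes of $f$ are at least }1\Big\}.
\end{equation}

\subsection{Overview of results}
\subsubsection{The asymptotic constant}

Let $\Lambda\subset\C$ be a hexagonal lattice with fundamental cell of area $\pi$. Put $\epsilon_\lambda=1$ for $\lambda\in2\Lambda$ and $\epsilon_\lambda=-1$ for the other $\lambda\in\Lambda$, and define
\begin{equation}\label{eq:kappa}
 \kappa=\sum_{\lambda\in\Lambda}\epsilon_\lambda(1-|\lambda|^2)e^{-|\lambda|^2/2}\approx3.7709 .
\end{equation}

\begin{theorem}\label{thm:main}
The limit $c=\lim_{N\to\infty}\mu_N/\sqrt N$ exists, and
\[
 0.5140<\sqrt{1-2/e}\le c\le\kappa^{-1/2}<0.5150 .
\]
\end{theorem}

We do not determine $c$ exactly. We expect that it equals the upper bound.

\subsubsection{An inequality in every degree}

The lower bound in Theorem~\ref{thm:main} is a consequence of an estimate involving all the roots. Multiple roots contribute zero to the sum below.

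\begin{theorem}\label{thm:lower}
Every polynomial $f$ of degree $N\ge2$ with roots $\zeta_1,\dots,\zeta_N$ satisfies
\[
 \sum_{j=1}^N\frac1{\mu(f,\zeta_j)^2}\le\frac1{1-2(1-1/N)^N}.
\]
In particular, $\mu(f)>\sqrt{(1-2/e)N}$.
\end{theorem}

\subsubsection{Distribution of mass}

\begin{theorem}\label{thm:mass}
Suppose $\deg f_N=N$ and $\mu(f_N)/\sqrt N\to c$. Then the probability measures $|f_N|^2d\sigma\big/\int|f_N|^2d\sigma$ converge weak$^*$ to $\sigma$.
\end{theorem}

Section~\ref{sec:transfer} describes the planar patterns that can be transferred to the sphere and carries out the transfer. In Section~\ref{sec:verify} we obtain such patterns from the hexagonal lattice and from well-conditioned polynomials. Section~\ref{sec:proofs} completes the proofs of the three theorems.

\section{Transfer of planar patterns to the sphere}\label{sec:transfer}
\subsection{Admissible families}

Throughout this section $R$ is a large parameter, and
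\[
 L=\log R,\qquad H=\sqrt L,\qquad \ell=L^4,\qquad W=R^{3/4}.
\]
The letter $C$ denotes constants independent of $R$ and $N$. The notation $o(1)$ refers to $R\to\infty$ and is uniform in the space variables. On the sphere we always take $N$ sufficiently large in terms of $R$.

\begin{definition}\label{def:adm}
Let $\gamma\ge0$. A family of entire functions $F_R$, indexed by an unbounded set of $R$, is \emph{$\gamma$-admissible} if the function $u=\log|F_R|^2-|z|^2$ and the zero set $Z$ of $F_R$ have the following properties. The zeros in $Q(2R)$ are simple, and
\begin{equation}\label{eq:A1}
 u^\flat\ge-o(1)\quad\text{on }Z\cap Q(2R).
\end{equation}
For every $z\in Q(2R)$,
\begin{equation}\label{eq:A2}
 \#(Z\cap D(z,1))\le CL,\qquad 2\log d(z,Z)-C\log L\le u(z)\le CL .
\end{equation}
Finally,
\begin{equation}\label{eq:A3}
 \int_{Q(R)}e^u\le(\gamma+o(1))\,4R^2,\qquad \int_{Q(R+W)\setminus Q(R-2W)}e^u\le CR^{15/8}.
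\end{equation}
\end{definition}

\begin{theorem}\label{thm:transfer}
If there is a $\gamma$-admissible family, then $\limsup_{N\to\infty}E_N\le\gamma$.
\end{theorem}

The proof occupies the rest of this section. We first build a tile whose zeros are surrounded by a continuous mass, and whose potential is raised by $H$ near the boundary. We then place copies of the tile on the sphere and replace the continuous mass by points. The last step causes errors of order $(\log L)^2$. The value of $H$ is chosen so that it dominates these errors, while $e^H=R^{o(1)}$.

\subsection{Construction of a tile}

\begin{lemma}\label{lem:tile}
Given a $\gamma$-admissible family, for each large $R$ in its index set there are a function $V$ on $Q(3R)$, a density $\rho$, and finite sets $Z_1\subset Y\subset Q(R+2)$ with the following properties.
\begin{itemize}
\item[(a)] $\Delta V=4\pi\big(\sum_{\zeta\in Z_1}\delta_\zeta+\rho\big)-4$, where $0\le\rho\le CL$ and $\rho=0$ on $Q(R-1)$. Outside $Q(R+\ell)$ we have $\rho=1/\pi$ and $V=H+o(1)$.
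\item[(b)] $V^\flat\ge-o(1)$ on $Z_1$, and $V^\flat\ge H-o(1)$ on $Z_1\setminus Q(R-W)$.
\item[(c)] Every unit disc contains at most $CL$ points of $Y$, and $V\ge H+2\log d(\cdot,Y)-C\log L$ outside $Q(R-W/2)$.
\item[(d)] $\int_{Q(R-2W)}e^V\le(\gamma+o(1))4R^2$ and $\int_{Q(R+3\ell)\setminus Q(R-2W)}e^V\le Ce^HR^{15/8}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nu$ and $\nu_0$ be the counting measures of $Z$ and of $Z_0=Z\cap Q(R)$, so that $\Delta u=4\pi\nu-4$ on $Q(2R)$.

\medskip\noindent\textbf{Smoothing the outer zeros.}
Fix a smooth radial probability density $\varphi$ supported in the unit disc, and put $g=2(\varphi*\log|\cdot|-\log|\cdot|)$. Then $g\ge0$, $g$ vanishes outside the unit disc, and $\Delta g=4\pi(\varphi-\delta_0)$. On $Q(3R/2)$ define
\[
 v=u+g*(\nu-\nu_0),\qquad \bar v=u+g*\nu=\varphi*u+\int|y|^2\varphi(y)\,dy ,
\]
where the last equality follows from the mean value property. We have $u\le v\le\bar v$. Moreover, $v=u$ on $Q(R-1)$, and $v=\bar v$ outside $Q(R+1)$.

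By \eqref{eq:A2}, for $r<1$ the set $\{d(\cdot,Z)<r\}$ meets each unit disc in area at most $CLr^2$. Hence the integral of $|\log d(\cdot,Z)|$ over such a disc is at most $C\log L$, and that of $|u|$ is at most $CL$. These bounds and Jensen's inequality give
\begin{equation}\label{eq:vbar}
 |\bar v|+|\nabla\bar v|+|\Delta\bar v|\le CL,\qquad \bar v\ge-C\log L,\qquad e^{\bar v}\le C\,\varphi*e^u .
\end{equation}

Choose a smooth $\theta$ with values in $[0,1]$, equal to $1$ on $Q(R+1)$ and to $0$ outside $Q(R+\ell)$, with $|D^k\theta|\le C\ell^{-k}$ for $k=1,2$. The function $\psi=\exp(-L^2\theta)$ satisfies $|\nabla\psi|+|\Delta\psi|\le CL^{-2}\psi$. Put
\[
 U_0=v-\psi\bar v .
\]
This function vanishes outside $Q(R+\ell)$, and we extend it by zero to the plane. Outside $Q(R+1)$ we have $U_0=(1-\psi)\bar v$, and there we define $\rho$ by
\[
 4\pi\rho=\Delta U_0+4=(1-\psi)(\Delta\bar v+4)+4\psi-2\nabla\psi\cdot\nabla\bar v-\bar v\Delta\psi .
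\]
Here $\Delta\bar v+4=4\pi\varphi*\nu\ge0$, and the last two terms are $O(\psi/L)$ by \eqref{eq:vbar}. So $0\le\rho\le CL$ for large $R$. On $Q(R+1)$ we put $\rho=\varphi*(\nu-\nu_0)$. Then $\rho$ has all the properties listed in (a).

The measure $\tau=\nu_0+\rho-1/\pi$ has compact support. Since $\psi=e^{-L^2}$ on $Q(R+1)$,
\begin{equation}\label{eq:tau}
 4\pi\tau=\Delta U_0+e^{-L^2}\mathbf 1_{Q(R+1)}\Delta\bar v .
\end{equation}
The last term is smaller than every negative power of $R$. As $U_0$ has compact support, it follows that
\begin{equation}\label{eq:pot}
 2\log|\cdot|*\tau=U_0+o(1)\quad\text{on }Q(3R).
\end{equation}

\medskip\noindent\textbf{Raising the potential.}
Choose a smooth $h$ with values in $[0,H]$, equal to $0$ on $Q(R-2W)$ and to $H$ outside $Q(R-W)$, with $|D^kh|\le CHW^{-k}$ for $1\le k\le3$. Let $X=-\nabla h/4$ and $T(z)=z+X(z)$. For large $R$, the map $T$ is a diffeomorphism of the plane with bi-Lipschitz constant $1+O(HW^{-2})$. It is the identity outside the frame $B=Q(R-W)\setminus Q(R-2W)$, and so it maps $B$ onto itself. Define
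\[
 Z_1=T(Z_0),\qquad Y=T(Z\cap Q(R+2)),\qquad V=H+2\log|\cdot|*\big(T_*\nu_0+\rho-1/\pi\big).
\]
The equation in (a) holds by construction. We claim that
\begin{equation}\label{eq:boost}
 V(Tz)=U_0(z)+h(Tz)+o(1),\qquad z\in Q(3R)\setminus Z_0 .
\end{equation}

Let $J$ be the density of the image of Lebesgue measure under $T$. Since $\rho=0$ on $B$,
\[
 T_*\nu_0+\rho-1/\pi=T_*\tau+(J-1)/\pi .
\]
Expanding $J=1/(\det DT\circ T^{-1})$ gives $J-1=\Delta h/4+O(H^2W^{-4})\mathbf 1_B$. The frame $B$ has area $O(RW)$, so on $Q(3R)$
\begin{equation}\label{eq:J}
 2\log|\cdot|*\frac{J-1}\pi=h-H+O(H^2W^{-3}RL)=h-H+o(1).
\end{equation}
Next,
\begin{equation}\label{eq:push}
 (\log|\cdot|*T_*\tau)(Tz)=(\log|\cdot|*\tau)(z)+\int k_z\,d\tau,\qquad
 k_z(y)=\log\Big|1+\frac{X(y)-X(z)}{y-z}\Big| ,
\end{equation}
where $X$ is treated as complex-valued. With $r=|y-z|$, differentiation gives
\[
 |k_z|\le\frac{CH}{W^2},\qquad|\nabla k_z|\le\frac{CH}{W^2r},\qquad|\Delta k_z|\le\frac{CH}{W^2r^2}+\frac{CH}{W^3r}.
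\]
Using a smooth cutoff, write $k_z=k'+k''$, where $k'$ is supported in $D(z,2)$ and $k''$ vanishes on $D(z,1)$. Since $|\tau|(D(z,2))\le CL$, we have $\int k'd\tau=o(1)$. For $k''$ we use \eqref{eq:tau} and integrate by parts. The integral of $|U_0|$ over any unit disc is at most $CL$, and therefore
\[
 \Big|\int k''d\tau\Big|\le\int|U_0||\Delta k''|+o(1)\le CL\Big(\frac{HL}{W^2}+\frac{HR}{W^3}\Big)+o(1)=o(1).
\]
Together with \eqref{eq:pot}, \eqref{eq:J}, and \eqref{eq:push}, this proves \eqref{eq:boost}.

\medskip\noindent\textbf{The remaining properties.}
Outside $Q(R+\ell)$, equation \eqref{eq:boost} reads $V=H+o(1)$, which completes (a). On $Q(R+1)$ we have $U_0=v+o(1)\ge u-o(1)$. Letting $z$ tend to a point of $Z_0$ in \eqref{eq:boost} and using \eqref{eq:A1}, we obtain (b). The same inequality and \eqref{eq:A2} give (c) on $Q(R+1)$. Outside that square, (c) follows from $U_0=(1-\psi)\bar v\ge-C\log L$.

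Finally, $U_0=u+o(1)$ on $Q(R-1)$, and $e^{U_0}\le C(1+\varphi*e^u)$ on the rest of $Q(R+3\ell)$ by \eqref{eq:vbar}. The Jacobian of $T$ is $1+o(1)$, so (d) follows from \eqref{eq:A3}.
\end{proof}

\subsection{Placing the tiles}

Fix $R$. For all sufficiently large $N$ we can choose charts of $S_N$ such that the images of $Q(R+3\ell)$ are disjoint, and the images of $Q(R)$ cover all but a fraction $C\ell/R$ of the sphere. To see this, cover all but a fraction $1/R$ of $\PP$ by finitely many disjoint small caps, on each of which stereographic projection distorts lengths by a factor at most $1+R^{-2}$. These caps do not depend on $N$. In each of them, scaled to $S_N$, take a square grid of spacing $2R+8\ell$, and discard the grid points within distance $3R$ of the boundary. Use the remaining points as centers, with axes parallel to the grid.

Write $\mathbf Q(r)$ for the union of the images of $Q(r)$ under these charts, and similarly $\mathbf Z_1$ and $\mathbf Y$. Let $\chi$ be a smooth cutoff equal to $1$ on $Q(R+2\ell)$ and supported in $Q(R+2\ell+1)$, with first and second derivatives bounded by $C$. Define $U$ on $S_N$ by
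\[
 U=H+\chi\,(V-H-q_N)
\]
in each of the chosen charts, and by $U=H$ outside $\mathbf Q(R+3\ell)$.

In a chart, four times the area measure of $S_N$ has density $4+\Delta q_N$. On $Q(R+3\ell)\setminus Q(R+\ell)$, the function $V-H$ is harmonic and $o(1)$, so its gradient is $o(1)$ on the support of $\nabla\chi$. Also, $q_N\to0$ with all derivatives on $Q(3R)$ as $N\to\infty$. By Lemma~\ref{lem:tile}(a), we conclude that $U=V+o(1)$ on each tile, and
\begin{equation}\label{eq:U}
 \Delta U=4\pi\Big(\sum_{\zeta\in\mathbf Z_1}\delta_\zeta+m\Big)-4\quad\text{on }S_N .
\end{equation}
Here $m$ is a nonnegative measure with density at most $CL$. Its density vanishes on $\mathbf Q(R-1)$ and is at least $1/4$ outside $\mathbf Q(R+\ell)$. Integrating \eqref{eq:U} shows that the total mass of $m$ is the integer $N-\#\mathbf Z_1$.

\subsection{Replacing the continuous mass by points}

We split $m$ into pieces of integer mass and replace each piece by points with the same first two moments. This method of approximating subharmonic functions is due to Yulmukhametov \cite{Yul}; see also Lyubarskii and Malinnikova \cite{LM}. We prove the version needed here, in which the new points must also be separated.

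\begin{lemma}\label{lem:split}
There is a decomposition $m=\sum_im_i$ into nonnegative measures of masses $p_i\in\{3,4,5\}$, with centers $c_i\in S_N$ and sizes $r_i$, such that:
\begin{itemize}
\item[(i)] $m_i$ is supported in $\{|z|\le r_i\}$, in a chart centered at $c_i$;
\item[(ii)] each $r_i$ has the form $16\ell\,2^{-k}$ with an integer $k\ge0$, and $r_i\ge1/(2L)$;
\item[(iii)] every cap of radius $r$ contains $c_i$ for at most $C$ indices $i$ with $r_i=r$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G$ be the closure of $S_N\setminus\mathbf Q(R+\ell)$. This set is connected. Take a maximal $\ell$-separated subset of $G$, and assign to each of its points the restriction of $m$ to the corresponding Voronoi cell in $S_N$. Each restriction is supported within distance $3\ell$ of its point. It has mass at least $\ell^2/C\ge6$, since a fixed fraction of the cap of radius $\ell/2$ about the point lies in $G$.

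Join two of the points if their distance is at most $3\ell$. The resulting graph is connected because $G$ is, so it has a rooted spanning tree. Proceed from the leaves to the root. Each vertex other than the root passes to its parent a multiple of its own original measure, of mass less than $3$, chosen so that the total mass it now holds is divisible by $3$. The root ends with an integer mass, at least $6$. Split off from it a multiple of mass $3$, $4$, or $5$, so that the rest has mass divisible by $3$. This is one of the pieces $m_i$; it is centered at the root and has size $16\ell$.

In a chart centered at a vertex, the measure held by that vertex is supported in a square of side $16\ell$. Subdivide this square dyadically until the side is at most $1/L$. The smallest squares carry mass at most $C/L<3$. Now proceed from small squares to large ones. Each square collects the measure left over by its four children, which has mass less than $12$. It splits off as many multiples of mass $3$ as possible, and leaves over the rest. Nothing is left over at the top, as the total mass is divisible by $3$.

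Give each piece the center and the side length of the square at which it was split off. Then (i) and (ii) hold. Each square produces at most three pieces, and the top squares have bounded overlap, which gives (iii).
\end{proof}

\begin{lemma}\label{lem:atoms}
There are a finite set $Z_2\subset S_N$ and a function $\Phi$ with $\Delta\Phi=4\pi(\sum_{\zeta\in Z_2}\delta_\zeta-m)$ such that:
\begin{itemize}
\item[(i)] every point of $Z_2$ is within distance $C\ell$ of $\supp m$, and at distance at least $L^{-C}$ from $\mathbf Y$;
\item[(ii)] $\Phi\le C(\log L)^2$ on $S_N$, and $\Phi=o(1)$ on $\mathbf Q(R-W)$;
\item[(iii)] $\Phi\ge-C(\log L)^2$ on $\mathbf Y$, and $\Phi^\flat\ge-C(\log L)^2$ on $Z_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider a piece $m_i$, in a chart centered at $c_i$. Put $p=p_i$ and $s_k=\int y^k\,dm_i(y)$, and define
\[
 P_i(z)=z^p-s_1z^{p-1}+\tfrac12(s_1^2-s_2)z^{p-2}-b_i,\qquad|b_i|\le r_i^p .
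\]
For every such $b_i$, the roots of $P_i$ lie in $\{|z|\le C_0r_i\}$, with an absolute constant $C_0\ge1$. Since $p\ge3$, Newton's identities show that their first two power sums are $s_1$ and $s_2$.

We choose the numbers $b_i$ one at a time. At step $i$, mark the critical points of $P_i$, which do not depend on $b_i$. Mark also the points of $\mathbf Y$ and the roots of the earlier polynomials that lie in $\{|z|\le2C_0r_i\}$. By Lemmas~\ref{lem:tile}(c) and \ref{lem:split}, at most $C\ell^2L^2=CL^{10}$ points are marked. Requiring $|P_i|\ge r_i^pL^{-6}$ at one marked point excludes a fraction at most $L^{-12}$ of the disc of possible $b_i$. So this can be required at all marked points simultaneously.

On $\{|z|\le2C_0r_i\}$ we have $|P_i'|\le Cr_i^{p-1}$. Hence each root of $P_i$ is at distance at least $L^{-8}$ from every marked point. As the critical points are marked, $|P_i'|\ge L^{-C}$ at the roots, and so the roots of $P_i$ are $L^{-C}$-separated. Let $Z_2$ be the set of roots of all the $P_i$. Its points are at distance at least $L^{-C}$ from each other and from $\mathbf Y$, and (i) holds.

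Put $\Phi=\sum_i\Phi_i$, where
\[
 \Phi_i(z)=2\log|P_i(z)|-2\int\log|z-y|\,dm_i(y).
\]
Call the piece $m_i$ \emph{near} a point if the coordinate $z$ of that point in the $i$th chart satisfies $|z|\le2C_0r_i$, and \emph{far} otherwise. For a far piece, expand $\log|1-y/z|$ in powers of $y/z$. The masses and the first two moments agree, so
\begin{equation}\label{eq:far}
 |\Phi_i|\le C(r_i/|z|)^3\le C\big(r_i/\dist(\cdot,c_i)\big)^3 .
\end{equation}
In particular, $\Phi_i$ extends harmonically to the antipode of $c_i$, and $\Phi$ has the stated Laplacian. For a near piece, the bound $CL$ on the density of $m_i$ and the inequality $r_i\le16\ell$ give
\begin{equation}\label{eq:near}
 \Phi_i=2\log|P_i|+O(\log L).
\end{equation}

There are $O(\log L)$ possible sizes. By Lemma~\ref{lem:split}(iii), for $s\ge r$ at most $C(s/r)^2$ pieces of size $r$ have centers within distance $s$ of a given point. It follows from \eqref{eq:far} that the far pieces contribute $O(\log L)$ in total, and that at most $C\log L$ pieces are near a given point.

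By \eqref{eq:near}, each near piece contributes at most $C\log L$. By the separation of the roots, it contributes at least $-C\log L$ to $\Phi$ at a point of $\mathbf Y$, and to $\Phi^\flat$ at a point of $Z_2$. This proves (iii) and the first part of (ii). A point of $\mathbf Q(R-W)$ is at distance at least $W/2$ from all the centers. There the pieces of size $r$ contribute $O(r/W)$ by \eqref{eq:far}, and so $\Phi=O(\ell/W)=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
By \eqref{eq:U} and Lemma~\ref{lem:atoms}, the function $U+\Phi$ solves \eqref{eq:poisson} for the $N$ distinct points of $\mathbf Z_1\cup Z_2$. Thus $U+\Phi=\log|f|^2$ for a polynomial $f$ of degree $N$.

We estimate the slopes of $f$ using Lemmas~\ref{lem:tile} and \ref{lem:atoms}. At a point of $\mathbf Z_1\cap\mathbf Q(R-W)$ we have $(U+\Phi)^\flat\ge-o(1)$. At the other points of $\mathbf Z_1$,
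\[
 (U+\Phi)^\flat\ge H-C(\log L)^2>0 .
\]
The points of $Z_2$ lie outside $\mathbf Q(R-W/2)$ and at distance at least $L^{-C}$ from $\mathbf Y$. So $U\ge H-C\log L$ at these points by Lemma~\ref{lem:tile}(c), and the last display holds for them as well. All slopes are therefore at least $1-o(1)$.

The number of tiles is at most $(1+o(1))\pi N/(4R^2)$. By Lemma~\ref{lem:tile}(d), the set $\mathbf Q(R-2W)$ contributes at most $\gamma+o(1)$ to $\int|f|^2d\sigma$. Since $\Phi\le H$ for large $R$, the rest of the sphere contributes at most
\[
 Ce^{2H}\big(R^{-1/8}+\ell/R\big)=o(1).
\]
After multiplying $f$ by a constant $1+o(1)$, we obtain $E_N\le\gamma+o(1)$ for all $N$ sufficiently large in terms of $R$. It remains to let $N\to\infty$ and then $R\to\infty$.
\end{proof}

\section{Verification of admissibility}\label{sec:verify}
\subsection{The hexagonal lattice}

The function used here is a multiple of the Weierstrass sigma function of $\Lambda$. It also serves as the model in Hedenmalm's zero packing problem \cite{Hed}. We define it by a series, from which the required average is easy to read off.

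\begin{proposition}\label{prop:hex}
We have $\limsup_{N\to\infty}E_N\le1/\kappa<0.5150^2$.
\end{proposition}

\begin{proof}
The nonzero values of $|\lambda|^2$ are $2\pi n/\sqrt3$ with $n=1,3,4,7,9,\dots$, and the first four have multiplicities $6,6,6,12$. To five decimal places, their contributions to \eqref{eq:kappa} are $2.57032$, $0.25696$, $-0.05727$, and $0.00090$. The origin contributes $1$, and the remaining terms have absolute sum less than $10^{-4}$. Hence $\kappa>3.7707>0.5150^{-2}$.

For an entire function $G$ and $\lambda\in\Lambda$, put
\[
 (\mathcal T_\lambda G)(z)=\epsilon_\lambda e^{\bar\lambda z-|\lambda|^2/2}G(z-\lambda).
\]
Then $|\mathcal T_\lambda G(z)|e^{-|z|^2/2}=|G(z-\lambda)|e^{-|z-\lambda|^2/2}$. If $\lambda,\lambda'$ have coordinates $(j,k),(j',k')$ in a basis of $\Lambda$, then $\epsilon_\lambda=(-1)^{j+k+jk}$ and $\operatorname{Im}(\bar\lambda\lambda')=\pm\pi(jk'-j'k)$. These identities give $\mathcal T_\lambda\mathcal T_{\lambda'}=\mathcal T_{\lambda+\lambda'}$. The entire function
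\[
 F(z)=\sum_{\lambda\in\Lambda}\epsilon_\lambda e^{\bar\lambda z-|\lambda|^2/2}(z-\lambda)
\]
is therefore fixed by every $\mathcal T_\lambda$, and $|F|^2e^{-|z|^2}$ is $\Lambda$-periodic. It is odd, and $F'(0)=\kappa$. Integrating the Laplacian of the periodic function $u=\log|F/\kappa|^2-|z|^2$ over a cell shows that $F$ has one zero per cell. Thus the zero set is $\Lambda$, and $u^\flat=0$ on it.

Expanding $\bar F$ as a series and unfolding the sum, we get
\[
 \int_{\C/\Lambda}|F|^2e^{-|z|^2}=\int_\C F(z)\,\bar z\,e^{-|z|^2}=\pi F'(0)=\pi\kappa .
\]
So $e^u$ has mean value $1/\kappa$. By periodicity, $u-2\log d(\cdot,\Lambda)$ is bounded. The constant family $F_R=F/\kappa$ is thus $(1/\kappa)$-admissible, and Theorem~\ref{thm:transfer} applies.
\end{proof}

\subsection{Patterns taken from well-conditioned polynomials}

\begin{proposition}\label{prop:window}
Suppose that $f_M$ has degree $M$ and all slopes at least $1$, and that $\sup_M\int|f_M|^2d\sigma<\infty$. Then, for every continuous $\eta\ge0$ on $\PP$ with $\int\eta\,d\sigma=1$,
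\[
 \limsup_{N\to\infty}E_N\le\liminf_{M\to\infty}\int\eta\,|f_M|^2d\sigma .
\]
\end{proposition}

\begin{proof}
Denote the right-hand side by $\gamma$, and pass to a subsequence along which it is a limit. Write $f=f_M$ and $R=M^{1/10}$. For a unitary $\mathcal U$, to be chosen, let
\[
 F_R(z)=(f\circ\mathcal U)(1,z/\sqrt M),\qquad u=\log|F_R|^2-|z|^2 .
\]
By Theorem~\ref{thm:transfer}, it suffices to make this family $\gamma$-admissible. On $Q(3R)$ we have $u=\log|f|^2+o(1)$ by \eqref{eq:chart}, and the chart distorts distances by a factor $1+o(1)$. Hence $u^\flat\ge-o(1)$ at all zeros in $Q(3R)$, which gives \eqref{eq:A1}.

\medskip\noindent\textbf{Verification of \eqref{eq:A3}.}
Choose $\mathcal U$ at random, with density $\eta(\mathcal U[1:0])$ with respect to the Haar probability measure. The image of $Q(3R)$ has angular diameter $O(R/\sqrt M)=o(1)$, and $\eta$ is uniformly continuous. So the expectation of $e^{u(z)}$ is $\gamma+o(1)$, uniformly for $z\in Q(3R)$. The weight
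\[
 \omega=\mathbf 1_{Q(R)}+R^{1/8}\mathbf 1_{Q(R+W)\setminus Q(R-2W)}+R^{-1}\mathbf 1_{Q(3R)}
\]
has integral $(1+o(1))4R^2$. We can therefore fix $\mathcal U$ so that $\int\omega e^u\le(\gamma+o(1))4R^2$. This gives \eqref{eq:A3}, and also $\int_{Q(3R)}e^u\le CR^3$.

\medskip\noindent\textbf{Verification of \eqref{eq:A2}.}
For fixed $z$, the entire function $G_z(y)=F_R(z+y)e^{-\bar zy-|z|^2/2}$ satisfies $\log|G_z(y)|^2=u(z+y)+|y|^2$. The mean value inequality for $|G_z|^2$ gives $e^{u(z)}\le CR^3$ on $Q(3R-1)$, which is the upper bound in \eqref{eq:A2}.

If $z\in Q(3R-5)$ is a zero, then $|G_z'(0)|\ge1/2$, and $|G_z|^2\le CR^3$ on $\{|y|=4\}$. By Jensen's formula for $G_z(y)/y$, there are at most $CL$ zeros in $D(z,2)$. Consequently, every unit disc centered in $Q(3R-6)$ contains at most $CL$ zeros.

For the lower bound, let $p\in S_M$ be such that neither $p$ nor its antipode is a root. In a chart centered at $p$, the polynomial $F$ of \eqref{eq:chart} has degree $M$ and simple roots $z_j$. The slope of $f$ at $z_j$ equals $|F'(z_j)|(1+|z_j|^2/M)^{1-M/2}$. The partial fraction expansion of $1/F$, evaluated at $0$, thus gives
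\[
 \frac1{|f(p)|}\le\sum_j\frac1{|z_j||F'(z_j)|}\le\sum_j\frac{(1+|z_j|^2/M)^{1-M/2}}{|z_j|}\le\sum_j\frac{e^{-t_j^2/8}}{t_j},
\]
where $t_j$ is the distance in $S_M$ from $p$ to the $j$th root. In the last step we used $t_j\le|z_j|$, $M\ge4$, $t_j^2/M\le\pi^2/4$, and $\log(1+x)\ge x/2$ on $[0,\pi^2/4]$. By continuity, the resulting bound holds for every $p$ that is not a root.

Now let $p$ be the image of $z\in Q(2R)$ under the chart given by $\mathcal U$. By the bound on the number of zeros in unit discs, the terms with $t_j\le R/2$ add up to at most $CL/d(z,Z)$. The other terms add up to at most $Me^{-R^2/32}=o(1)$. Hence $u(z)\ge2\log d(z,Z)-C\log L$, as required.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\subsection{The inequality in every degree}

We spread each root uniformly over a cap of $\sigma$-measure $1/N$. Lieb and Narnhofer \cite{LN} used smearing of this kind to bound the energy of jellium. Here it is applied to the exponential of the potential.

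\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Work on $S_N$, and let $u=\log|f|^2$. In a chart centered at $\zeta_j$, put $x_j=|z|^2/(N+|z|^2)$. Under $\sigma$, this variable is uniformly distributed on $[0,1]$. Let
\[
 b(x)=Nx(1-x)^{N-1},\qquad\beta=b(1/N)=\max_{[0,1]}b .
\]
Then $b(x_j)$ is the squared modulus of a polynomial with slope $1$ at $\zeta_j$ and all other roots at the antipode. Let $B_j=\{x_j<1/N\}$, and put $g_j=\log(b(x_j)/\beta)$ on $B_j$ and $g_j=0$ elsewhere. Then $g_j\le0$. Since $b'(1/N)=0$, the Laplacian of $g_j$ has no mass on $\partial B_j$, and
\[
 \Delta g_j=4\pi\delta_{\zeta_j}-4\cdot\mathbf 1_{B_j}.
\]
With $n=\sum_j\mathbf 1_{B_j}$, the function $w=u-\sum_jg_j$ satisfies $\Delta w=4(n-1)$. In particular, $w$ is of class $C^1$, and it is subharmonic on each $B_j$.

The inequality $\prod_j(1-t_j)\ge1-\sum_jt_j$ for $t_j\in[0,1]$ gives
\[
 |f|^2=e^w\prod_je^{g_j}\ge e^w(1-n)+\sum_j\mathbf 1_{B_j}e^{g_j}e^w .
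\]
The first term has nonnegative integral over $S_N$, because
\[
 \int e^w(1-n)=-\frac14\int e^w\Delta w=\frac14\int e^w|\nabla w|^2 .
\]
The function $e^w$ is subharmonic on $B_j$, and $g_j$ is rotationally symmetric about $\zeta_j$. Therefore
\[
 \int_{B_j}e^{g_j}e^w\,d\sigma\ge\frac{e^{w(\zeta_j)}}\beta\int_0^{1/N}b(x)\,dx
 =\frac{e^{w(\zeta_j)}}\beta\cdot\frac{1-2(1-1/N)^N}{N+1}.
\]
At a simple root, $e^{w(\zeta_j)}=\beta\,a(\zeta_j)^2\prod_{k\ne j}e^{-g_k(\zeta_j)}\ge\beta\,a(\zeta_j)^2$. At a multiple root the slope vanishes, so the same lower bound holds. Summing over $j$, we obtain
\[
 \|f\|^2=(N+1)\int|f|^2d\sigma\ge\big(1-2(1-1/N)^N\big)\sum_ja(\zeta_j)^2 .
\]
This is the first assertion. The second follows from $(1-1/N)^N<1/e$.
\end{proof}

\subsection{The limit and the distribution of mass}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:hex}, the sequence $E_N$ is bounded. Apply Proposition~\ref{prop:window} to the minimizers in \eqref{eq:EN}, with $\eta\equiv1$. This gives $\limsup E_N\le\liminf E_N$, so $E_N$ converges. By \eqref{eq:EN}, $\mu_N/\sqrt N$ converges to a number $c$ with $c^2=\lim E_N$. The bounds on $c$ follow from Proposition~\ref{prop:hex} and Theorem~\ref{thm:lower}.
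\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Normalize $f_N$ so that its least slope is $1$. Then $\int|f_N|^2d\sigma\to c^2>0$. By Proposition~\ref{prop:window}, every weak$^*$ cluster point of the measures $|f_N|^2d\sigma$ is at least $c^2\sigma$. Since it has total mass $c^2$, it equals $c^2\sigma$.
\end{proof}

\section{Further directions}

\noindent\textbf{The value of the constant.}
We conjecture that $c=\kappa^{-1/2}$. It would suffice to improve the bound $e/(e-2)\approx3.7844$, given by Theorem~\ref{thm:lower} for large $N$, to $\kappa+o(1)$. Equality in the proof of that theorem requires the caps $B_j$ to tile the sphere, so an improvement must measure the effect of their overlaps.

\medskip
\noindent\textbf{Minimizers of the logarithmic energy.}
Polynomials whose roots minimize the logarithmic energy have condition number of order $\sqrt N$ \cite{Etayo}. We do not know whether they attain the constant $c$. Our construction deliberately increases $|f|$ near the defects of the configuration, and energy minimizers have no evident reason to do so.

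\medskip
\noindent\textbf{Systems of equations.}
The same asymptotic question can be asked for $n$ equations of large degree on $\mathbb P^n$. Our proof relies on prescribing the roots of a polynomial freely, which is not possible for systems.

\end{document}
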